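\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title[The diffusion-dispersion threshold]{The sharp diffusion-dispersion threshold for the Korteweg--de Vries--Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Korteweg--de Vries--Burgers equation $u_t+uu_x+\delta u_{xxx}=\eps u_{xx}$ on the line with arbitrary data in $L^2$.
We show that if $\eps\to0$ and $\delta=o(\eps)$, then the solution converges to the entropy solution of the inviscid Burgers equation, in $L^4$ at every positive time and at an algebraic rate in $\eps+|\delta|/\eps$.
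This replaces the classical condition $\delta=O(\eps^2)$ and is optimal: for smooth data and $|\delta|/\eps$ bounded away from zero, even weak convergence fails after the first shock.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}
This paper concerns the Korteweg--de Vries--Burgers equation
\begin{equation}
 u_t+uu_x+\delta u_{xxx}=\eps u_{xx},\qquad u(0,\cdot)=u_0\in L^2(\RR),
 \label{kdvb}
\end{equation}
where $u=u(t,x)$ is real-valued, $\eps>0$, and $\delta\in\RR$.
Setting both parameters to zero gives the inviscid Burgers equation
\begin{equation}
 U_t+\tfrac12(U^2)_x=0,\qquad U(0,\cdot)=u_0 .
 \label{burgers}
\end{equation}
We prove that $u$ converges to the entropy solution $U$ of~\eqref{burgers} when $\eps\to0$ and $\delta/\eps\to0$, and that the second condition cannot be weakened.

The two extreme cases are classical.
For $\delta=0$, convergence to the entropy solution is due to Hopf~\cite{H}.
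For $\eps=0$, Lax and Levermore~\cite{LL} showed that rapid oscillations develop after the breaking time, and the weak limit no longer solves~\eqref{burgers}.
The problem is to determine how much dispersion a given viscosity can overcome.
Schonbek~\cite{S} used compensated compactness to obtain convergence along a subsequence to a weak solution of~\eqref{burgers} when $\delta=O(\eps^2)$, and to the entropy solution under a stronger restriction.
Her method was extended to other fluxes, other regularizations, and higher dimensions in~\cite{LN,KL,HT}.
For nonconvex fluxes, the scale $\delta\sim\eps^2$ is indeed critical, because nonclassical shocks appear there; see~\cite{L}.

For the convex flux in~\eqref{kdvb}, the traveling waves lose their monotonicity at $\delta\sim\eps^2$~\cite{BS}.
However, their oscillations occupy a region whose length is only of order $|\delta|/\eps$.
Perthame and Ryzhik~\cite{PR} proved that the traveling wave converges strongly to the entropic shock throughout the range of \emph{moderate dispersion}
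\[
 \delta=o(\eps).
\]
This singles out $\delta\sim\eps$ as the expected threshold, in agreement with the formal modulation theory of~\cite{AKN,GuP}; see also the survey~\cite{EHS}.
To our knowledge, convergence for the Cauchy problem past the formation of shocks has remained open in the whole range $\eps^2\ll|\delta|\ll\eps$.

Here we close this gap.
Our result holds for all data of finite energy, needs no preparation of the data, and comes with an error estimate at each positive time.

The method is adapted from the work of Ingimarson, Kukavica, and Xu~\cite{IKX} on the Kuramoto--Sivashinsky equation.
They correct the energy by a functional of the smoothed gradient $\p_xP_su$, where $P_s=e^{s\p_x^2}$, integrated over the scales $s\in[0,S]$.
The correction is bounded by a fraction of the energy, and the integration in $s$ turns the Burgers nonlinearity into a coercive local variance at the scale~$S$.
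They then eliminate the initial norm by exploiting a sublinear inequality on time intervals.
We use both steps.
Their particular correction is too sensitive to dispersion, so we change its integrand.
Once the integral in $s$ is evaluated, our correction is an interaction functional of Varadhan's type, related to those in~\cite{GO,GP}.

The results are stated in Section~\ref{sec2}.
Section~\ref{sec3} contains the proof of convergence.
After an example explaining the choice of the correction, we state two energy inequalities.
Proposition~\ref{P1} says that the fourth KdV invariant is coercive and is dissipated by~\eqref{kdvb}, with no relation between $\eps$ and~$\delta$.
Proposition~\ref{P2} gives a quartic dissipation for the corrected energy, with an error of relative size $|\delta|/\eps$.
Together they yield a smoothing estimate from $L^2$ to~$L^4$.
We then identify the limit by a quantitative form of the argument of De~Lellis, Otto, and Westdickenberg~\cite{DOW}, which shows that a single entropy selects the entropy solution (see also Panov~\cite{Pa}).
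The two propositions are proved in Section~\ref{sec4}, and the optimality of the threshold in Section~\ref{sec5}.

\section{Main results}\label{sec2}
We write $\|f\|_p=\|f\|_{L^p(\RR)}$ and $\|f\|=\|f\|_2$, and we set $H^\infty=\bigcap_kH^k(\RR)$.
Integrals without limits are taken in $x$ over~$\RR$.
Except in Section~\ref{sec5}, the letter $C$ stands for universal constants.

For $u_0\in L^2$, the problem~\eqref{kdvb} has a unique solution $u\in C([0,\infty);L^2)\cap C^\infty((0,\infty);H^\infty)$, and $u\in C([0,\infty);H^2)$ if $u_0\in H^2$.
This is a standard consequence of Duhamel's formula and the energy identity; see~\cite{MR} for much rougher data.
The entropy solution of~\eqref{burgers} is given by the Hopf--Lax formula
\begin{equation}
 U=V_x,\qquad
 V(t,x)=\min_{y\in\RR}\Bigl(h_0(y)+\frac{(x-y)^2}{2t}\Bigr),\qquad
 h_0(x)=\int_0^xu_0(y)\,dy .
 \label{HL}
\end{equation}
It is a weak solution of~\eqref{burgers}, and it is the Kruzhkov solution when $u_0$ is bounded.

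\begin{Theorem}\label{T1}
There are universal constants $C,\gamma>0$ with the following property.
Let $\eps>0$, $\delta\in\RR$, $A>0$, and $\|u_0\|\leq A$.
Then, for every $t>0$,
\begin{equation}
 \|u(t)\|_4^4+\delta^2\|u_{xx}(t)\|^2
 \leq \frac{CA^{10/3}}{t^{2/3}}+\frac{CA^2}{t^2}\Bigl(\frac{\delta}{\eps}\Bigr)^2 .
 \label{main1}
\end{equation}
If
\begin{equation}
 \sigma=\frac{\eps}{A^{4/3}t^{1/3}}+\frac{|\delta|/\eps}{(At)^{2/3}}\leq1,
 \label{sigma}
\end{equation}
then
\begin{equation}
 \|u(t)-U(t)\|_4\leq \frac{CA^{5/6}}{t^{1/6}}\,\sigma^\gamma .
 \label{main2}
\end{equation}
In particular, if $\eps\to0$ and $\delta/\eps\to0$, then $\sup_{t\geq t_0}\|u(t)-U(t)\|_4\to0$ for every $t_0>0$, uniformly for $u_0$ in bounded subsets of $L^2$.
\end{Theorem}

The proof gives $\gamma=1/1320$, and the exponent $1/6$ for the uniform distance between the primitives of $u$ and~$U$.
We have not tried to optimize these exponents.
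The range of parameters, on the other hand, is optimal.

\begin{Theorem}\label{T2}
Let $u_0\in H^2(\RR)$ be nonzero, and let $T$ exceed the breaking time $T_*=1/\max(-u_0')$.
Let $u_n$ solve~\eqref{kdvb} with parameters $\eps_n,\delta_n\to0$ such that $\inf_n|\delta_n|/\eps_n>0$.
Then no subsequence of $u_n$ converges to $U$ in the sense of distributions on $(0,T)\times\RR$.
\end{Theorem}

Thus, for such $u_0$ and $T$ and for any $\eps_n,\delta_n\to0$, the solutions converge to $U$ on $(0,T)\times\RR$ if and only if $\delta_n/\eps_n\to0$.

\section{Proof of Theorem~\ref{T1}}\label{sec3}
Given $T>0$, let $\ell=(AT)^{2/3}$.
The function $(T/\ell)\,u(Tt,\ell x)$ solves~\eqref{kdvb} with the parameters $\eps T/\ell^2$ and $\delta T/\ell^3$, and its initial norm is at most one.
The entropy solution scales in the same way.
It therefore suffices to prove Theorem~\ref{T1} for $A=t=1$.
Accordingly, we assume in this section that
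\[
 \|u_0\|\leq1,\qquad\text{and we write}\qquad \beta=\frac{|\delta|}{\eps},\qquad \sigma=\eps+\beta .
\]
For $t>0$, we have the local balance laws
\begin{align}
 u_t+j_x&=0, & j&=\tfrac12u^2+\delta u_{xx}-\eps u_x,
 \label{mass}\\
 (u^2)_t+q_x&=-2\eps u_x^2, & q&=\tfrac23u^3+2\delta uu_{xx}-\delta u_x^2-2\eps uu_x .
 \label{localenergy}
\end{align}
Integration of the second one gives
\begin{equation}
 \frac{d}{dt}\|u\|^2+2\eps\|u_x\|^2=0 .
 \label{energy}
\end{equation}
In particular, $\|u(t)\|\leq1$ and $\eps\int_0^\infty\|u_x\|^2\,dt\leq\frac12$.

\subsection{A motivating example}\label{sec3a}
This subsection is heuristic and is not used in the proofs.
The dissipation in~\eqref{energy} degenerates as $\eps\to0$, so a uniform regularity estimate has to come from the nonlinearity.
Let $w=\p_xP_su$.
The correction $\frac12\int_0^S\!\int w|w|\,dx\,ds$ of~\cite{IKX} extracts from $uu_x$ the dissipation $\frac S2\|\p_xP_Su\|_3^3$.
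In~\eqref{kdvb}, the dispersive term adds to the time derivative of this correction the quantity
\[
 -\delta\int_0^S\!\!\int|w|\,w_{xxx}\,dx\,ds
 =\delta\int_0^S\!\!\int\sgn(w)\,w_xw_{xx}\,dx\,ds
 \leq\frac{|\delta|}2\|u_x\|\|u_{xx}\| .
\]
Dispersive oscillations have wavelength $|\delta|^{1/2}$.
For them, the right side has size $|\delta|^{1/2}\|u_x\|^2$, and~\eqref{energy} absorbs it only when $\delta=O(\eps^2)$.

We therefore replace the factor $|w|$ by $u^2$, on which dispersion acts only through the flux in~\eqref{localenergy}.
As we shall see, the dispersive error then becomes
\[
 3\delta\int u_x^2\,(u-P_Su)\,dx .
\]
If $u$ were bounded, the time integral of this error would be $O(\beta)$ by~\eqref{energy}, which is the desired size.
Equation~\eqref{kdvb} has no maximum principle, however, so a second estimate is needed to control large values of~$u$.

\subsection{The energy inequalities}\label{sec3b}
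Let $P_sf=p_s*f$, where $p_s(x)=(4\pi s)^{-1/2}e^{-x^2/(4s)}$.
The operators $P_s$ form a semigroup of contractions on each $L^p$, and $\p_sP_s=\p_x^2P_s$.
We measure oscillation at the length $\sqrt S$ by
\[
 Q_S(f)=\iint p_S(x-y)\bigl(f(x)-f(y)\bigr)^4\,dx\,dy .
\]

\begin{Lemma}\label{L1}
Let $r,S>0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,itemsep=2pt]
\item For $k\in\{0,1,2\}$ and $1\leq p\leq\infty$, we have $\|\p_x^kP_{r^2}f\|_\infty\leq Cr^{-k-1/p}\|f\|_p$.
\item If $\phi_x\in L^2$, then $\|\phi-P_{r^2}\phi\|_\infty\leq Cr^{1/2}\|\phi_x\|$.
If $\phi$ is also bounded, then $\|P_{r^2}\phi_x\|_4^2\leq Cr^{-1}\|\phi\|_\infty\|\phi_x\|$.
\item If $f\in L^4$, then
\[
 \|f-P_Sf\|_4^4\leq Q_S(f),\qquad
 \|f-P_{2S}f\|_4^4\leq3\bigl(\|f\|_4^4-\|P_Sf\|_4^4\bigr).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Part~(i) is H\"older's inequality for the kernel.
The first bound in~(ii) follows from $|\phi(x)-\phi(y)|\leq|x-y|^{1/2}\|\phi_x\|$, and the second from $\|g\|_4^2\leq\|g\|_\infty\|g\|$ and~(i).
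The first bound in~(iii) is Jensen's inequality.
For the second, we use
\[
 a^4-b^4-4b^3(a-b)\geq\tfrac13(a-b)^4
\]
with $a=f(y)$ and $b=P_Sf(x)$, and we integrate against $p_S(x-y)\,dx\,dy$.
The left side gives $\|f\|_4^4-\|P_Sf\|_4^4$.
By Jensen's inequality in $x$, the right side gives at least $\frac13\|f-P_{2S}f\|_4^4$.
\end{proof}

Our substitute for the maximum principle is the fourth conserved quantity of the KdV equation~\cite{MGK},
\[
 I(f)=\int\Bigl(\frac14f^4-3\delta ff_x^2+\frac95\delta^2f_{xx}^2\Bigr)\,dx
 =\int\Bigl(\frac14f^4+\frac32\delta f^2f_{xx}+\frac95\delta^2f_{xx}^2\Bigr)\,dx .
\]
It is the classical source of $H^2$ bounds for fixed $\delta$; see~\cite{BSm}.
The last integrand is an indefinite quadratic form in $(f^2,\delta f_{xx})$.
Nevertheless, an integration over the heat scales shows that $I$ is coercive, uniformly in~$\delta$.
All the dispersive errors below will be bounded by
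\[
 R(f)=\int\bigl(|\delta|^{4/3}|f_x|^{8/3}+\delta^2f_{xx}^2\bigr)\,dx .
\]

\begin{Proposition}\label{P1}
For $f\in H^\infty$ and $S>0$,
\begin{equation}
 \frac1C\bigl(\|f\|_4^4+\delta^2\|f_{xx}\|^2\bigr)\leq I(f)\leq C\bigl(\|f\|_4^4+\delta^2\|f_{xx}\|^2\bigr)
 \label{coercive}
\end{equation}
and
\begin{equation}
 \|f\|_4^4-\|P_Sf\|_4^4\leq48\bigl(I(f)-I(P_Sf)\bigr).
 \label{excess}
\end{equation}
If $u$ solves~\eqref{kdvb}, then $I(u(t))$ is nonincreasing on $(0,\infty)$, and
\begin{equation}
 \int_a^\infty R(u)\,dt\leq C\beta\,\|u(a)\|\,I(u(a))^{1/2},\qquad a>0 .
 \label{Rbound}
\end{equation}
\end{Proposition}

For $S>0$, we define the correction
\begin{equation}
 H_S(f)=\int_0^S\!\!\int f^2\,\p_xP_sf\,dx\,ds .
 \label{HS}
\end{equation}

\begin{Proposition}\label{P2}
There is a universal constant $c_0>0$ with the following property.
Let $u$ solve~\eqref{kdvb}, let $a,S,A>0$ with $\|u(a)\|\leq A$, and put $\kappa=c_0/(AS^{1/4})$.
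Then, for $t\geq a$,
\begin{equation}
 \frac12\|u\|^2\leq\|u\|^2+\kappa H_S(u)\leq\frac32\|u\|^2
 \label{comparable}
\end{equation}
and
\begin{equation}
 \frac{d}{dt}\bigl(\|u\|^2+\kappa H_S(u)\bigr)+\eps\|u_x\|^2+\frac{\kappa}{24}Q_S(u)\leq C\kappa R(u).
 \label{corrected}
\end{equation}
\end{Proposition}

Both propositions are proved in Section~\ref{sec4}.

\subsection{The smoothing estimate}\label{sec3c}
Write $Y(t)=I(u(t))$.
We integrate~\eqref{corrected} in time, divide by $\kappa$, and use~\eqref{Rbound} and~\eqref{comparable}.
This gives
\begin{equation}
 \int_a^\infty\bigl(Q_S(u)+R(u)\bigr)\,dt\leq CS^{1/4}\|u(a)\|^3+C\beta\|u(a)\|\,Y(a)^{1/2},\qquad a,S>0 .
 \label{Qbound}
\end{equation}
The right side is sublinear in $Y(a)$.
The next lemma uses this to remove $Y(a)$ altogether, by the interval argument in the proof of~\cite[Theorem~2.1]{IKX}.

\begin{Lemma}\label{L2}
For every $t>0$, we have $Y(t)\leq Ct^{-2/3}+C\beta^2t^{-2}$.
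\end{Lemma}

\begin{proof}
Lemma~\ref{L1}(i) gives $\|P_Su\|_4^4\leq\|P_Su\|_\infty^2\leq CS^{-1/2}$.
By~\eqref{coercive} and Lemma~\ref{L1}(iii),
\[
 Y\leq C\bigl(Q_S(u)+S^{-1/2}+R(u)\bigr).
\]
Let $0<a<b$.
We average this inequality over $[a,b]$, use~\eqref{Qbound} and the monotonicity of $Y$, and choose $S=(b-a)^{4/3}$.
The result is
\begin{equation}
 Y(b)\leq\frac{C}{(b-a)^{2/3}}+\frac{C\beta}{b-a}\,Y(a)^{1/2}.
 \label{sublinear}
\end{equation}
Now let $M$ be the maximum of $r^2Y(t/2+r)$ over $0\leq r\leq t/2$.
We may assume that $M>0$, so it is attained at some $r>0$.
Apply~\eqref{sublinear} with $a=t/2+r/2$ and $b=t/2+r$, and multiply by $r^2$.
Since $r^2Y(a)\leq4M$, we obtain $M\leq Ct^{4/3}+C\beta M^{1/2}$.
Hence $(t/2)^2Y(t)\leq M\leq Ct^{4/3}+C\beta^2$.
\end{proof}

Together with~\eqref{coercive}, the lemma proves~\eqref{main1}.
For the rest of the proof of Theorem~\ref{T1} we assume $\sigma\leq1$.
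Note that $|\delta|=\eps\beta\leq\sigma^2$.

\subsection{Comparison with the Hopf--Lax formula}\label{sec3d}
By~\eqref{mass}, there is a smooth function $h$ on $(0,\infty)\times\RR$ with $h_x=u$ and $h_t=-j$.
For every $r>0$, Lemma~\ref{L1} gives
\begin{equation}
 \|h-P_{r^2}h\|_\infty\leq Cr^{1/2},\qquad
 \|P_{r^2}(u^2)\|_\infty\leq\frac Cr,\qquad
 \Bigl\|\p_tP_{r^2}h+\frac12P_{r^2}(u^2)\Bigr\|_\infty\leq\frac{C\sigma}{r^{3/2}}+\frac{C\sigma^2}{r^{5/2}} .
 \label{hsmooth}
\end{equation}
It follows that $h(t,\cdot)$ converges uniformly, as $t\to0$, to a primitive of $u_0$.
We fix the additive constant by requiring $h(0,\cdot)=h_0$.
For $r\geq\sigma$, the last two bounds in~\eqref{hsmooth} imply $\|\p_tP_{r^2}h\|_\infty\leq C/r$.
The choice $r=|t-t'|^{2/3}+\sigma$ then yields
\begin{equation}
 \|h(t)-h(t')\|_\infty\leq C|t-t'|^{1/3}+C\sigma^{1/2},\qquad t,t'\geq0 .
 \label{modulus}
\end{equation}

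\begin{Lemma}\label{L3}
For $0<t\leq1$, we have $\|h(t)-V(t)\|_\infty\leq C\sigma^{1/6}$.
\end{Lemma}

\begin{proof}
Put $\theta=\sigma^{1/2}$.

\textit{Step 1. The upper bound.}
Let $\bar h=P_{\theta^2}h$.
Since $(P_su)^2\leq P_s(u^2)$, the estimate~\eqref{hsmooth} gives $\bar h_t+\frac12\bar h_x^2\leq C\sigma^{1/4}$.
Thus $\bar h_t+m\bar h_x\leq\frac12m^2+C\sigma^{1/4}$ for every $m\in\RR$.
Integrating along the segment from $(0,y)$ to $(t,x)$, we get
\[
 \bar h(t,x)\leq\bar h(0,y)+\frac{(x-y)^2}{2t}+C\sigma^{1/4}.
\]
Since $|h-\bar h|\leq C\sigma^{1/4}$ and $y$ is arbitrary, $h\leq V+C\sigma^{1/4}$.

\textit{Step 2. A barrier from below.}
Fix $t_1\in(0,1]$ and $x_1\in\RR$.
It remains to show that
\begin{equation}
 h(t_1,x_1)\geq V(t_1,x_1)-C\theta^{1/3}.
 \label{lower}
\end{equation}
If $t_1\leq2\theta$, this follows from~\eqref{modulus} and $V\leq h_0$.
Assume that $t_1>2\theta$, and set
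\[
 c=\min_{y\in\RR}\Bigl(h(\theta,y)+\frac{(y-x_1)^2}{2(t_1-\theta)}\Bigr).
\]
By~\eqref{HL} and~\eqref{modulus},
\begin{equation}
 V(t_1,x_1)-C\theta^{1/3}\leq c\leq h(\theta,x_1).
 \label{cbound}
\end{equation}
For $t\in[\theta,t_1-\theta]$, define
\[
 \zeta=c-\frac{(x-x_1)^2}{2(t_1-t)}+\eps\log\frac{t_1-t}{t_1-\theta},\qquad
 v=\zeta_x,\qquad g=\zeta-h,\qquad z=u-v .
\]
Then $\zeta_t+\frac12v^2=\eps v_x$ and $v_x=-1/(t_1-t)$, and the definition of $c$ ensures that $g(\theta,\cdot)\leq0$.
At a point where $g>0$, the bounds~\eqref{modulus} and~\eqref{cbound} give
\[
 \frac{(x-x_1)^2}{2(t_1-t)}\leq h(\theta,x_1)-h(t,x)\leq C+|x-x_1|^{1/2}.
\]
Since $t_1-t\leq1$, this implies first $|x-x_1|\leq C$ and then
\begin{equation}
 |x-x_1|\leq C(t_1-t)^{1/2}\quad\text{whenever }g(t,x)>0 .
 \label{support}
\end{equation}

\textit{Step 3. A weighted energy.}
Following the idea of~\cite{DOW}, we test the energy balance with $g_+=\max(g,0)$.
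Since $v$ is affine in $x$ and solves~\eqref{kdvb}, we have
\[
 g_x=-z,\qquad g_t=vz+\tfrac12z^2+\delta z_{xx}-\eps z_x,
\]
and
\[
 \bigl(\tfrac12z^2\bigr)_t+\bigl(\tfrac12vz^2+\tfrac13z^3+\delta zz_{xx}-\tfrac12\delta z_x^2-\eps zz_x\bigr)_x
 =-\tfrac12v_xz^2-\eps z_x^2 .
\]
The function $J(t)=\frac12\int g_+z^2\,dx$ is Lipschitz by~\eqref{support}, and $J(\theta)=0$.
One integration by parts shows that, for almost every $t$,
\[
 J'-\frac{J}{t_1-t}+\eps\int g_+z_x^2\,dx
 =\int_{\{g>0\}}\Bigl(-\frac1{12}z^4+\frac12z^2(\eps z_x-\delta z_{xx})+\frac12\delta zz_x^2\Bigr)\,dx .
\]
By Young's inequality, the integrand on the right is at most $C(\eps^2z_x^2+\delta^2z_{xx}^2+|\delta|^{4/3}|z_x|^{8/3})$.
Here $z_{xx}=u_{xx}$ and $|z_x|\leq|u_x|+\theta^{-1}$.
Also, $\eps^2\theta^{-2}+|\delta|^{4/3}\theta^{-8/3}\leq2\sigma$, and the set $\{g(t,\cdot)>0\}$ has measure at most~$C$.
Consequently,
\[
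 \frac{d}{dt}\bigl((t_1-t)J\bigr)\leq C\bigl(\eps^2\|u_x\|^2+R(u)+\sigma\bigr).
\]
We integrate over $[\theta,t_1-\theta]$ and use~\eqref{energy} and~\eqref{Rbound}.
Since $Y(\theta)\leq C\theta^{-2/3}$ by Lemma~\ref{L2},
\[
 \theta J(t_1-\theta)\leq C\sigma+C\beta Y(\theta)^{1/2}\leq C\theta^{5/3}.
\]

\textit{Step 4. The lower bound.}
At the time $t=t_1-\theta$, the identity $g_x=-z$, the Cauchy--Schwarz inequality, and~\eqref{support} give
\[
 \|g_+\|_\infty^3\leq C\Bigl(\int g_+^{1/2}|z|\,dx\Bigr)^2\leq C\theta^{1/2}J(t_1-\theta)\leq C\theta^{7/6}.
\]
In particular, $g(t_1-\theta,x_1)\leq C\theta^{1/3}$, and thus $h(t_1-\theta,x_1)\geq c+\eps\log\theta-C\theta^{1/3}$.
Since $\eps\leq\theta^2$, we obtain~\eqref{lower} from~\eqref{modulus} and~\eqref{cbound}.
\end{proof}

\subsection{Conclusion of the proof}\label{sec3e}
Lemma~\ref{L3} controls the low frequencies of $u-U$, while~\eqref{Qbound} controls the high frequencies of $u$ on average in time.
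The monotonicity of $I$ then transfers the averaged estimate to a fixed time.

\begin{proof}[Proof of Theorem~\ref{T1}]
It remains to prove that $\|u(1)-U(1)\|_4\leq C\sigma^\gamma$.
We start with two properties of the entropy solution:
\begin{equation}
 \|U(t)\|\leq1,\qquad \|U(t)-P_{r^2}U(t)\|_4^4\leq Cr,\qquad \tfrac12\leq t\leq1,\quad r>0 .
 \label{Ureg}
\end{equation}
The first follows from Lemma~\ref{L3} and weak lower semicontinuity, on taking $\delta=0$ and letting $\eps\to0$.
For the second, note that $V-x^2/(2t)$ is concave in $x$, so $U_x\leq2$.
Let $f=P_sU(t)$ with $s>0$.
The function $(f^3)_x$ has integral zero and is bounded above by $6f^2$, whence $\|(f^3)_x\|_1\leq12$.
It follows that $\|f\|_\infty\leq C$ and, since $|a-b|^3\leq4|a^3-b^3|$, that $\|f(\cdot+y)-f\|_4^4\leq C|y|$.
Letting $s\to0$ gives $Q_{r^2}(U(t))\leq Cr$, and Lemma~\ref{L1}(iii) completes the proof of~\eqref{Ureg}.

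Next, we decompose
\[
 u-U=(u-P_{r^2}u)+P_{r^2}(h-V)_x+(P_{r^2}U-U).
\]
For the first term, we use Lemma~\ref{L1}(iii) and~\eqref{Qbound} with $a=1/2$, noting that $Y(1/2)\leq C$.
For the second, we use Lemmas~\ref{L1}(ii) and~\ref{L3}, and for the third we use~\eqref{Ureg}.
With $r=\sigma^{2/15}$, we find
\begin{equation}
 \int_{1/2}^1\bigl(\|u-U\|_4^4+\delta^2\|u_{xx}\|^2\bigr)\,dt
 \leq C\bigl(r^{1/2}+\sigma+r^{-2}\sigma^{1/3}+r\bigr)\leq C\sigma^{1/15}.
 \label{averaged}
\end{equation}

Now put $\omega=\sigma^{1/330}$, so that $\sigma^{1/15}=\omega^{22}$.
By~\eqref{averaged}, there is $t_0\in[1-\omega^{18}/2,1]$ such that
\begin{equation}
 \|u(t_0)-U(t_0)\|_4^4+\delta^2\|u_{xx}(t_0)\|^2\leq C\omega^4 .
 \label{goodtime}
\end{equation}
From here on, let $r=\omega^4$, $S=r^2$, and $f=u(1)$.
By~\eqref{Ureg} and~\eqref{goodtime}, $\|u(t_0)-P_Su(t_0)\|_4\leq C\omega$.
By~\eqref{modulus}, $\|h(t_0)-h(1)\|_\infty\leq C\omega^6$, so Lemma~\ref{L1}(ii) gives $\|P_S(u(t_0)-f)\|_4\leq C\omega$.
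Therefore
\begin{equation}
 \|u(t_0)-P_Sf\|_4\leq C\omega .
 \label{close}
\end{equation}
The second formula for $I$ shows that
\[
 \bigl|I(\phi)-\tfrac14\|\phi\|_4^4\bigr|\leq\tfrac32\|\phi\|_4^2\,\|\delta\phi_{xx}\|+\tfrac95\|\delta\phi_{xx}\|^2 .
\]
We apply this to $\phi=u(t_0)$ and to $\phi=P_Sf$.
In both cases $\|\phi\|_4\leq C$ by Lemma~\ref{L2}.
Moreover, $\|\delta\phi_{xx}\|\leq C\omega$, by~\eqref{goodtime} in the first case and by $\|\delta\p_x^2P_Sf\|\leq\sigma^2/S$ in the second.
Since $I(f)\leq I(u(t_0))$, we conclude from~\eqref{close} that
\[
 I(f)-I(P_Sf)\leq I(u(t_0))-I(P_Sf)\leq C\omega .
\]
By~\eqref{excess} and Lemma~\ref{L1}(iii), this implies $\|f-P_{2S}f\|_4\leq C\omega^{1/4}$.
Finally, Lemma~\ref{L1}(ii), Lemma~\ref{L3}, and~\eqref{Ureg} give
\[
 \|P_{2S}f-U(1)\|_4\leq C(\sigma^{1/6}/r)^{1/2}+Cr^{1/4}\leq C\omega .
\]
Hence $\|u(1)-U(1)\|_4\leq C\omega^{1/4}=C\sigma^{1/1320}$.
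\end{proof}

\begin{Remark}\label{R1}
Propositions~\ref{P1} and~\ref{P2} hold, with the same proofs, for $L$-periodic solutions of mean zero.
In that setting $\|u\|_4\leq C\|u-P_{L^2}u\|_4$ and $\|u\|\leq CL^{1/4}Y^{1/4}$.
Thus~\eqref{Qbound} with $S=L^2$ gives
\[
 (b-a)Y(b)\leq CL^{1/4}(L+\beta)\,Y(a)^{3/4}.
\]
Repeating the proof of Lemma~\ref{L2} with the weight $r^4$ in place of $r^2$, we obtain
\[
 \|u(t)\|_{L^2(0,L)}\leq\frac{CL^{1/2}(L+|\delta|/\eps)}{t},\qquad t>0,
\]
for initial data of any size.
This is the counterpart of the term $CL^{3/2}/t$ in~\cite[Theorem~2.1]{IKX}.
\end{Remark}

\section{Proofs of Propositions~\ref{P1} and~\ref{P2}}\label{sec4}
In both proofs, an integral over the smoothing scale reduces to its boundary terms.
No relation between $\eps$ and $\delta$ is assumed in this section.

\subsection{The fourth invariant along the heat flow}\label{sec4a}

\begin{proof}[Proof of Proposition~\ref{P1}]
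\textit{Step 1. Two identities.}
The variational derivative of $I$ is
\[
 I'(f)=f^3+3\delta f_x^2+6\delta ff_{xx}+\tfrac{18}5\delta^2f_{xxxx}.
\]
The conservation of $I$ by the KdV flow is the identity
\begin{equation}
 \int I'(f)\,(ff_x+\delta f_{xxx})\,dx=0 .
 \label{conserved}
\end{equation}
Indeed, the coefficients of $\delta^0$ and $\delta^3$ are integrals of derivatives.
The coefficients of $\delta$ and $\delta^2$ are
\begin{align*}
 \int\bigl(f^3f_{xxx}+3ff_x^3+6f^2f_xf_{xx}\bigr)\,dx&=(3+3-6)\int ff_x^3\,dx=0,\\
 \int\bigl(3f_x^2f_{xxx}+6ff_{xx}f_{xxx}+\tfrac{18}5ff_xf_{xxxx}\bigr)\,dx&=(-6-3+9)\int f_xf_{xx}^2\,dx=0 .
\end{align*}
Next, let $D(f)=-\int I'(f)f_{xx}\,dx$.
Since $\int f_x^2f_{xx}\,dx=0$ and $\int ff_{xx}^2\,dx=-\int ff_xf_{xxx}\,dx$,
\[
 D(f)=\int\Bigl(3f^2f_x^2+6\delta ff_xf_{xxx}+\frac{18}5\delta^2f_{xxx}^2\Bigr)\,dx
 =3\|ff_x+\delta f_{xxx}\|^2+\frac35\|\delta f_{xxx}\|^2 .
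\]
The eigenvalues of the quadratic form $3a^2+6ab+\frac{18}5b^2$ lie in $[\frac14,7]$.
Therefore
\begin{equation}
 \tfrac14\bigl(\|ff_x\|^2+\|\delta f_{xxx}\|^2\bigr)\leq D(f)\leq7\bigl(\|ff_x\|^2+\|\delta f_{xxx}\|^2\bigr).
 \label{D}
\end{equation}

\textit{Step 2. Integration over the scales.}
Let $N(f)=\frac1{12}\|f\|_4^4+\frac12\delta^2\|f_{xx}\|^2$, and write $\phi=P_sf$.
Then
\[
 -\frac{d}{ds}I(\phi)=D(\phi),\qquad
 -\frac{d}{ds}N(\phi)=\|\phi\phi_x\|^2+\|\delta\phi_{xxx}\|^2 .
\]
Integrating~\eqref{D} over $s\in[0,S]$, we get
\[
 \tfrac14\bigl(N(f)-N(P_Sf)\bigr)\leq I(f)-I(P_Sf)\leq7\bigl(N(f)-N(P_Sf)\bigr).
\]
This implies~\eqref{excess}, because $\|P_Sf_{xx}\|\leq\|f_{xx}\|$.
As $S\to\infty$, we have $P_Sf\to0$ in $H^2$, and we obtain~\eqref{coercive}.

\textit{Step 3. The dispersive error.}
By~\eqref{conserved}, a solution of~\eqref{kdvb} satisfies $\frac{d}{dt}I(u)=-\eps D(u)$.
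Hence $I(u)$ is nonincreasing and, since $I\geq0$,
\begin{equation}
 \eps\int_a^\infty D(u)\,dt\leq I(u(a)).
 \label{Dint}
\end{equation}
Integration by parts gives
\[
 \|f_{xx}\|^2\leq\|f_x\|\|f_{xxx}\|,\qquad
 \|f_x\|_3^3=-2\int f|f_x|f_{xx}\,dx\leq2\|ff_x\|\|f_{xx}\| .
\]
By H\"older's inequality,
\[
 \int|f_x|^{8/3}\,dx\leq\|f_x\|^{2/3}\|f_x\|_3^2\leq C\|f_x\|\,\|ff_x\|^{2/3}\|f_{xxx}\|^{1/3}.
\]
In view of~\eqref{D}, these bounds yield
\[
 R(f)\leq C|\delta|\,\|f_x\|\,D(f)^{1/2}=C\beta\bigl(\eps\|f_x\|^2\bigr)^{1/2}\bigl(\eps D(f)\bigr)^{1/2}.
\]
Now~\eqref{Rbound} follows from~\eqref{energy}, \eqref{Dint}, and the Cauchy--Schwarz inequality in time.
\end{proof}

\subsection{The corrected energy}\label{sec4b}

\begin{proof}[Proof of Proposition~\ref{P2}]
\textit{Step 1. The smoothed equation.}
Let
\[
 G=\int_0^S\p_xP_su\,ds,\qquad K=1-P_S,
\]
so that $H_S(u)=\int u^2G\,dx$.
Since $\int_0^S\p_x^2P_s\,ds=-K$, applying $\p_xP_s$ to~\eqref{mass} and integrating in $s$ leaves only boundary terms:
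\begin{equation}
 G_t=Kj,\qquad G_x=-Ku .
 \label{G}
\end{equation}
By Lemma~\ref{L1}(i) and~(ii),
\begin{equation}
 \|G\|_\infty\leq CS^{1/4}\|u\|,\qquad \|Ku\|_\infty\leq CS^{1/4}\|u_x\| .
 \label{Gbound}
\end{equation}
In particular, $|H_S(u)|\leq CAS^{1/4}\|u\|^2$ for $t\geq a$, which gives~\eqref{comparable} if $c_0$ is small.
By~\eqref{localenergy} and~\eqref{G},
\[
 \frac{d}{dt}H_S(u)=\int\bigl(u^2Kj-q\,Ku-2\eps u_x^2G\bigr)\,dx=J_1+J_2+J_3,
\]
where $J_2$ collects the terms containing $\eps$, $J_3$ those containing $\delta$, and $J_1$ the rest.
Recall that $K$ is self-adjoint and commutes with $\p_x$.

\textit{Step 2. The transport term.}
We have $J_1=\frac12\int u^2K(u^2)\,dx-\frac23\int u^3Ku\,dx$.
Combining the formula
\[
 \int\phi\,K\psi\,dx=\frac12\iint p_S(x-y)\bigl(\phi(x)-\phi(y)\bigr)\bigl(\psi(x)-\psi(y)\bigr)\,dx\,dy
\]
with the identity $\frac12(\xi^2-\eta^2)^2-\frac23(\xi^3-\eta^3)(\xi-\eta)=-\frac16(\xi-\eta)^4$, we obtain
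\[
 J_1=-\frac1{12}Q_S(u).
\]

\textit{Step 3. The linear terms.}
After an integration by parts, \eqref{Gbound} gives
\[
 J_2=4\eps\int uu_x\,Ku\,dx-2\eps\int u_x^2G\,dx\leq C\eps AS^{1/4}\|u_x\|^2 .
\]
In the dispersive term, the second derivatives cancel:
\[
 J_3=\delta\int\bigl((u^2)_{xx}-2uu_{xx}+u_x^2\bigr)Ku\,dx=3\delta\int u_x^2\,Ku\,dx .
\]
By Young's inequality and Lemma~\ref{L1}(iii), $J_3\leq\frac1{24}Q_S(u)+CR(u)$.
Altogether,
\[
 \frac{d}{dt}H_S(u)+\frac1{24}Q_S(u)\leq C\eps AS^{1/4}\|u_x\|^2+CR(u).
\]
We multiply by $\kappa$ and add~\eqref{energy}.
For $c_0$ small enough, this gives~\eqref{corrected}.
\end{proof}

\begin{Remark}\label{R2}
The quartic term controls the local variance $\tau=P_{S/2}(u^2)-(P_{S/2}u)^2$, since $Q_S(u)\geq4\|\tau\|^2$ by Jensen's inequality.
By the reverse local Poincar\'e inequality~\cite[Lemma~4.1]{IKX}, it follows that $Q_S(u)\geq4S^2\|\p_xP_{S/2}u\|_4^4$, which corresponds to the cubic dissipation in~\cite{IKX}.
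Proposition~\ref{P1} relies on the exact identity~\eqref{conserved}, so our argument does not cover general convex fluxes.
\end{Remark}

\section{Proof of Theorem~\ref{T2}}\label{sec5}
We show that convergence to $U$ would force the energy dissipation to vanish, whereas $U$ loses energy at shocks.
In this section, constants may depend on $u_0$, $T$, and the sequences, but not on~$n$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\Omega=(0,T)\times\RR$.
Suppose that, after passing to a subsequence, $u_n\to U$ in the sense of distributions on $\Omega$.
Since $u_0\in H^2$, the energy identity and Proposition~\ref{P1} give
\begin{equation}
 \|u_n\|+\|u_n\|_4+\|\delta_n\p_x^2u_n\|+|\delta_n|\,\|\p_xu_n\|^2\leq C,\qquad t\geq0,
 \label{uniform}
\end{equation}
where the last term is bounded by interpolation between the first and the third.

\textit{Step 1. The convergence is strong.}
Along a further subsequence, $u_n\rightharpoonup U$ and $u_n^2\rightharpoonup W$ weakly in $L^2(\Omega)$.
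Also, $U\in L^4(\Omega)$.
Passing to the limit in~\eqref{kdvb} and subtracting~\eqref{burgers}, we get $(W-U^2)_x=0$.
Since $W-U^2\in L^2(\Omega)$, it follows that $W=U^2$.

By~\eqref{uniform} and $\eps_n\leq C|\delta_n|$, the energy flux $q$ in~\eqref{localenergy} is bounded in $L^1(\RR)$, uniformly in $n$ and~$t$.
We test~\eqref{localenergy} with a cutoff that vanishes for $|x|\leq\rho$ and equals one for $|x|\geq2\rho$, and obtain
\[
 \int_{|x|\geq2\rho}u_n(t)^2\,dx\leq\int_{|x|\geq\rho}u_0^2\,dx+\frac C\rho,\qquad 0\leq t\leq T .
\]
Thus $\iint_\Omega u_n^2\to\iint_\Omega U^2$, and $u_n\to U$ strongly in $L^2(\Omega)$.

\textit{Step 2. The dissipation vanishes.}
The sequence $\delta_n\p_x^2u_n$ is bounded in $L^2(\Omega)$ and tends to zero as a distribution, so it tends to zero weakly in $L^2(\Omega)$.
By Step~1,
\[
 \eps_n\iint_\Omega(\p_xu_n)^2\leq C|\delta_n|\iint_\Omega(\p_xu_n)^2
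 =C\Bigl|\iint_\Omega u_n\,\delta_n\p_x^2u_n\Bigr|\to0 .
\]
Therefore~\eqref{energy} implies
\begin{equation}
 \int_0^T\|U(t)\|^2\,dt=T\|u_0\|^2 .
 \label{noloss}
\end{equation}

\textit{Step 3. Shocks dissipate energy.}
We recall the proof of this classical fact.
Fix $t>0$, and let $F(y)=\frac12y^2+th_0(y)$, a superlinear function of class $C^2$.
Let $Z$ be the set where $F$ agrees with its convex envelope.
The minimizers in~\eqref{HL} are the points $y\in Z$ with $F'(y)=x$.
For almost every $x$ there is exactly one, and then $U(t,x)=(x-y)/t=u_0(y)$.
Since $F''=1+tu_0'$ is nonnegative on $Z$, a change of variables gives the first identity in
\[
 \|U(t)\|^2=\int_Zu_0^2F''\,dy,\qquad \|u_0\|^2=\int_\RR u_0^2F''\,dy,
\]
and the second follows from $\int u_0^2u_0'\,dy=0$.
Each component $(a,b)$ of $\RR\setminus Z$ is bounded.
With $m=F'(a)$, the function $\Phi(y)=F(y)-F(a)-m(y-a)$ is positive on $(a,b)$, and $\Phi=\Phi'=0$ at both endpoints.
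Since $tu_0=\Phi'-(y-m)$, integration by parts gives
\[
 t^2\int_a^bu_0^2F''\,dy=\int_a^b\bigl(\Phi'-(y-m)\bigr)^2\Phi''\,dy=\int_a^b\bigl((\Phi')^2+2\Phi\bigr)\,dy>0 .
\]
Hence $\|U(t)\|\leq\|u_0\|$ for all $t>0$.
The inequality is strict for $t>T_*$, because $F$ is then not convex.
Since $T>T_*$, this contradicts~\eqref{noloss}.
\end{proof}

\end{document}
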